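\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\newtheorem{Exa}[The]{Example}

\begin{document}

\title[The constants in the Hausdorff measure of Brownian motion]
{The constants in the exact Hausdorff measure of Brownian paths, graphs and double points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the constant in the 1962 theorem of Ciesielski and Taylor. In dimension $d\ge3$, the Hausdorff measure of the Brownian path up to time $t$, in the gauge $r^2\log\log(1/r)$, equals $2j^2t$, where $j$ is the first positive zero of the Bessel function $J_{d/2-2}$. We also find the constants for the double points in $\R^3$ and for the graph of linear Brownian motion. In all three cases the Hausdorff measure equals the spherical Hausdorff measure.
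\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Many random sets carry a natural measure, such as an occupation time, a local time or a volume. A central theme in the theory of random fractals is that this measure can be recovered from the set alone, as a Hausdorff measure with a suitable gauge. Results of this type are known for Brownian and stable paths, their graphs and multiple points, the Brownian tree and the Brownian sphere, see \cite{CT62}, \cite{DLG06}, \cite{JP68}, \cite{LG87}, \cite{LG89}, \cite{LG22}, \cite{PT69}, \cite{Ray63}, \cite{Tay64}. As a rule, they identify the two measures only up to a constant factor, whose existence comes from a zero-one law.

The model result concerns a standard Brownian motion $W$ in $\R^d$, with $d\ge3$. Let us set
\[
\phi_{\alpha,\beta}(r)=r^\alpha\big(\log\log(1/r)\big)^\beta .
\]
We write $\cH^\phi$ for the Hausdorff measure built from the sums $\sum\phi(\diam S_i)$, and $\cS^\phi$ for its spherical version. L\'evy \cite{Levy53} showed that the path has locally finite measure for $\phi=\phi_{2,1}$. Ciesielski and Taylor \cite{CT62} then proved that almost surely
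\begin{equation}\label{eq:CT}
\cH^{\phi_{2,1}}\big(W[0,t]\big)=c_d\,t
\end{equation}
for some $c_d\in(0,+\infty)$, see also \cite{LG85}. To our knowledge, $c_d$ has not been determined in any dimension. Exact constants are known for some random subsets of the line, notably ranges of stable subordinators, by Hawkes \cite{Haw73}, and Brownian level sets, by Perkins \cite{Per81}. There the covering sets may always be taken to be intervals.

In higher dimensions the covering sets have arbitrary shapes. The usual tool is the density theorem of Rogers and Taylor \cite{RT61}, which replaces a set of diameter $r$ by a ball of radius $r$ centred at one of its points. For the gauge $\phi_{2,1}$ this loses a factor $4$. Thus even the sharp law of the iterated logarithm for sojourn times in balls, proved in \cite{CT62}, does not give $c_d$. We remove this loss and obtain the following result.

\begin{The}[Measure of the path]\label{the:path}
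Let $d\ge3$, let $\phi=\phi_{2,1}$ and let $j_{d/2-2}$ be the first positive zero of $J_{d/2-2}$. Then almost surely, for all $t\ge0$,
\[
\cH^\phi\big(W[0,t]\big)=\cS^\phi\big(W[0,t]\big)=2\,j_{d/2-2}^2\;t .
\]
In particular, $c_3=\pi^2/2$ and $c_5=2\pi^2$.
\end{The}

The proof computes the density of the occupation measure along \emph{all} small sets containing a given point. This density appears in 2.10.17 and 2.10.18 of \cite{Fed69}. Magnani \cite{Mag15} named it the \emph{Federer density} and showed that it represents a measure with respect to a Hausdorff measure with no loss of constants. In our setting, only boundedly many shapes need to be examined at each point and scale. Each of them contributes through the exponential tail of its sojourn time. The rearrangement inequality of Brascamp, Lieb and Luttinger \cite{BLL74}, together with the isodiametric inequality, shows that the ball has the largest contribution. The use of rearrangements for Brownian functionals is classical, see \cite{AS82}, and exponential moments of sojourn times are also the basis of the study of thick points in \cite{DPRZ00}.

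The same argument applies to the intersection $\Sigma$ of two independent paths in $\R^3$. Le Gall \cite{LG87}, \cite{LG89} proved that the restriction of $\cH^{\phi_{1,2}}$ to $\Sigma$ is a constant multiple of the intersection measure $\ell$, which is recalled in Definition~\ref{def:ell}. To express the constant, let $u$ solve the Lane--Emden equation
\begin{equation}\label{eq:LE}
u''+\frac2s\,u'+u^3=0,\qquad u(0)=1,\quad u'(0)=0,
\end{equation}
and let $m$ be the value of $s\,u(s)$ at its first positive critical point.

\begin{The}[Measure of the double points]\label{the:double}
Let $\Sigma$ be the intersection of the paths of two independent Brownian motions in $\R^3$ started at the origin, and let $\phi=\phi_{1,2}$. Then almost surely
\[
\cH^\phi\res\Sigma=\cS^\phi\res\Sigma=8\pi m^4\,\ell .
\]
\end{The}

Numerically, $m\approx1.170$ and $8\pi m^4\approx47.2$. For this theorem we rely on the upper tail asymptotics of $\ell$ found by K\"onig and M\"orters \cite{KM02}, who also described the rate for a ball by an ordinary differential equation.

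Our last result concerns the graph $\Gr[0,t]=\{(s,W_s):0\le s\le t\}$. Its exact gauge is $\phi_{2,1}$ for $d\ge3$, by Jain and Pruitt \cite{JP68}, and $\phi_{3/2,1/2}$ for $d=1$, by Pruitt and Taylor \cite{PT69}, see also \cite{Xiao97}. For $d=1$ a different extremal problem appears, and we can solve it for every norm of the plane.

\begin{The}[Measure of the graph]\label{the:graph}
The following formulae hold almost surely, for all $t\ge0$.
\begin{enumerate}
\item Let $d=1$ and $\phi=\phi_{3/2,1/2}$. Equip $\R^2$ with any norm, and let $w(s)$ be the Lebesgue measure of $\{y\in\R:\|(s,y)\|\le1/2\}$. Then
\[
\cH^\phi\big(\Gr[0,t]\big)=\cS^\phi\big(\Gr[0,t]\big)=\Big(2\int_\R w(s)^2\,ds\Big)^{-1/2}\,t .
\]
For the Euclidean norm, this equals $\frac{\sqrt3}{2}\,t$.
\item Let $d\ge3$ and $\phi=\phi_{2,1}$. For the Euclidean norm of $\R^{1+d}$,
\[
\cH^\phi\big(\Gr[0,t]\big)=\cS^\phi\big(\Gr[0,t]\big)=2\,j_{d/2-2}^2\;t .
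\]
\end{enumerate}
\end{The}

The earlier theorems on these Hausdorff measures enter our proofs only to discard negligible sets. The planar motion, whose gauge has a different form \cite{Ray63}, \cite{Tay64}, is not treated here.

\section{Densities, intersection measures and known facts}\label{sect:facts}

We denote by $B(x,r)$ the closed ball of centre $x$ and radius $r$, and by $|A|$ the Lebesgue measure of $A$. A \emph{gauge} is one of the functions $\phi=\phi_{\alpha,\beta}$ with $\alpha,\beta>0$, extended by $\phi(0)=0$. It is increasing near zero, and $\phi(\lambda r)/\phi(r)\to\lambda^\alpha$ as $r\to0^+$. In a finite dimensional normed space we set
\[
\cH^\phi(E)=\lim_{\delta\to0^+}\inf\Big\{\sum_i\phi(\diam S_i):\ E\subset\bigcup_iS_i,\ \diam S_i\le\delta\Big\},
\]
where the sets $S_i$ are closed. Allowing only balls, we get $\cS^\phi$. Clearly $\cH^\phi\le\cS^\phi\le2^\alpha\cH^\phi$.

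\begin{Def}[Federer density and centred density]
For a Radon measure $\mu$ and a point $x$, we define
\begin{align*}
F^\phi(\mu,x)&=\lim_{\ep\to0^+}\sup\Big\{\frac{\mu(S)}{\phi(\diam S)}:\ x\in S,\ S\text{ closed},\ 0<\diam S<\ep\Big\},\\
D^\phi(\mu,x)&=\limsup_{r\to0^+}\frac{\mu(B(x,r))}{\phi(2r)} .
\end{align*}
\end{Def}

The next statement is a special case of the differentiation theorems in \cite{Fed69} and \cite{Mag15}. We include its short proof.

\begin{The}\label{the:density}
Let $\mu$ be a Radon measure concentrated on a Borel set $\Sigma$, with $\cH^\phi\res\Sigma\ll\mu$. If $c>0$ and $F^\phi(\mu,x)\le1/c\le D^\phi(\mu,x)$ for $\mu$-a.e.\ $x$, then
\[
\cH^\phi\res\Sigma=\cS^\phi\res\Sigma=c\,\mu .
\]
\end{The}

\begin{proof}
The three measures vanish on $\mu$-negligible sets. Hence it suffices to consider a bounded Borel set $E\subset\Sigma$ at every point of which the density bounds hold.

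Let $t>1/c$. Let $E_k$ be the set of $x\in E$ such that $\mu(S)\le t\phi(\diam S)$ for all closed $S\ni x$ with $\diam S\le1/k$. Points of $E$ are not atoms, so $E_k\uparrow E$. The outer measure of $E_k$ is at most $t\cH^\phi(E)$, and therefore $\mu(E)\le t\cH^\phi(E)$.

Now let $0<t<1/c$, let $V\supset E$ be open and bounded, and let $\delta>0$ be small. The balls $B\subset V$ with $\diam B\le\delta$ and $\mu(B)>t\phi(\diam B)$ cover $E$ finely. Vitali's covering lemma gives disjoint balls $B_i$ of this family such that
\[
E\subset\bigcup_{i\le k}B_i\cup\bigcup_{i>k}5B_i\qquad\text{for every }k .
\]
We have $\sum_i\phi(\diam B_i)\le\mu(V)/t$, so the contribution of the enlarged balls tends to zero as $k\to\infty$. Letting $\delta\to0^+$ and taking the infimum over $V$, we get $\cS^\phi(E)\le\mu(E)/t$. Since $\cH^\phi\le\cS^\phi$, the claim follows as $t\to1/c$.
\end{proof}

We treat paths and double points together. Until the end of Section~\ref{sect:formulae}, the norm is Euclidean, $\B=B(0,1)$ and we are in one of the two cases
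\[
p=1,\ d\ge3\qquad\text{or}\qquad p=2,\ d=3 .
\]
We set $\alpha=d-p(d-2)$ and $\phi=\phi_{\alpha,p}$. Thus $\phi=\phi_{2,1}$ in the first case and $\phi=\phi_{1,2}$ in the second. Under $\P_x$, with $x=(x_1,\ldots,x_p)$, the processes $W^1,\ldots,W^p$ are independent standard Brownian motions in $\R^d$ with $W^i_0=x_i$. Unless otherwise stated, they start at the origin. We define the closed set $\Sigma=\bigcap_iW^i[0,+\infty)$.

\begin{Def}[Intersection measure]\label{def:ell}
If $p=1$, let $\nu$ be the Lebesgue measure on $[0,+\infty)$. If $p=2$, let $\nu$ be the vague limit on $[0,+\infty)^2$ of
\[
g_\ep\big(W^1_{s_1}-W^2_{s_2}\big)\,ds_1\,ds_2\qquad\text{as }\ep\to0^+,
\]
where $g_\ep$ is the heat kernel. The \emph{intersection measure} $\ell$ is the image of $\nu$ under $(s_1,\ldots,s_p)\mapsto W^1_{s_1}$. We define $\ell_R$ in the same way, killing each motion when it leaves the open ball of centre $0$ and radius $R$, and we set $\ell_\infty=\ell$.
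\end{Def}

For $p=1$, this is the occupation measure. We recall some standard facts for $p=2$, see \cite{GHR84}, \cite[Chapter~2]{Chen10} and \cite[Section~2]{KM02}. The limit $\nu$ exists almost surely and has finite expectation on bounded sets. It is supported on $\{W^1_{s_1}=W^2_{s_2}\}$ and it charges no line parallel to an axis. In particular, the restriction of $\nu$ to a product of intervals is determined by the corresponding pieces of the paths.

In both cases, Brownian scaling shows that $\ell(rA)$ under $\P_{rx}$ has the law of $r^\alpha\ell(A)$ under $\P_x$. Let $G_R$ be the Green function of $-\frac12\Delta$ in the ball of radius $R$, and let $G=G_\infty$, a multiple of $|x-y|^{2-d}$. The moment formula of Kac and Le Gall states that
\begin{equation}\label{eq:moments}
\E_x\big[\ell_R(A)^k\big]=\int_{A^k}\prod_{i=1}^p\Big(\sum_{\sigma}G_R(x_i,y_{\sigma(1)})\prod_{j=2}^kG_R(y_{\sigma(j-1)},y_{\sigma(j)})\Big)\,dy
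\end{equation}
for $R\le\infty$, where $\sigma$ runs over the permutations of $\{1,\ldots,k\}$. Taking $k=1$, we see that $\ell$ is almost surely a Radon measure with $\ell(\{0\})=0$. On $\B\times\B$, the function $G$ is bounded away from zero and $G-G_R\to0$ uniformly. Hence
\begin{equation}\label{eq:GR}
G_R\ge\gamma_R\,G\quad\text{on }\B\times\B,\qquad\text{where }\gamma_R\le1\text{ and }\lim_{R\to\infty}\gamma_R=1 .
\end{equation}

Let $\dot H^1$ be the space of functions in $L^{2d/(d-2)}(\R^d)$ with square integrable gradient. All our constants will be expressed through
\begin{equation}\label{eq:Theta}
\Theta=\inf\Big\{\frac p2\int_{\R^d}|\nabla\psi|^2:\ \psi\in\dot H^1,\ \int_\B|\psi|^{2p}=1\Big\}.
\end{equation}
Since $2p<2d/(d-2)$, the restriction map $\dot H^1\to L^{2p}(\B)$ is compact. Thus the infimum is attained and $\Theta>0$. Symmetric decreasing rearrangement does not increase the energy and does not decrease $\int_\B|\psi|^{2p}$. So we can fix a minimizer $\psi\ge0$ that is radial and nonincreasing. Its Euler--Lagrange equation is $-\frac p2\Delta\psi=\Theta\,\psi^{2p-1}{\bf 1}_\B$, that is,
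\begin{equation}\label{eq:EL}
\int_\B G(x,y)\,\psi(y)^{2p-1}\,dy=\frac p\Theta\,\psi(x).
\end{equation}
The exponent is subcritical, so $\psi$ is bounded by the usual bootstrap. Then \eqref{eq:EL} shows that $\psi$ is positive, of class $C^1$, and a multiple of $|x|^{2-d}$ outside $\B$.

We quote the following result in the form given in \cite[Section~1.2]{KMu13}.

\begin{The}[\cite{KM02}]\label{the:KM}
Let $p=2$, $d=3$ and $1<R<\infty$. Then
\[
\lim_{a\to\infty}a^{-1/2}\log\P_0\big(\ell_R(\B)>a\big)=-\Theta_R,
\]
where $\Theta_R\ge\Theta$ is the infimum in \eqref{eq:Theta} restricted to $H^1_0(\{|x|<R\})$.
\end{The}

\section{Federer density of the intersection measure}\label{sect:density}

This section contains the main step of the paper. We show that at a typical point no family of sets is denser than the centred balls.

\begin{The}[Density of the intersection measure]\label{the:main}
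Almost surely, for $\ell$-a.e.\ $x$ we have
\[
F^\phi(\ell,x)=D^\phi(\ell,x)=2^{-\alpha}\,\Theta^{-p}.
\]
\end{The}

We need two lemmas. The first is an estimate that is uniform in the shape of the set and in the starting points.

\begin{Lem}\label{lem:exp}
For each $0<\theta<\Theta$ there is $C_\theta<\infty$ such that
\[
\E_x\exp\Big(\theta\,\big(\rho^{-\alpha}\ell(U)\big)^{1/p}\Big)\le C_\theta
\]
for all $x\in(\R^d)^p$, all $\rho>0$ and all compact sets $U$ with $\diam U\le2\rho$.
\end{Lem}

\begin{proof}
We first observe that for nonnegative random variables $Y$ and $Z$,
\begin{equation}\label{eq:compare}
\E Y^k\le\E Z^k\ \text{ for all integers }k\ge1\quad\Longrightarrow\quad\E e^{\theta Y^{1/p}}\le2\,\E e^{\theta Z^{1/p}} .
\end{equation}
For $p=1$ we expand the exponential. For $p=2$ we expand $\cosh(\theta\sqrt Y)$ and use $\cosh s\le e^s\le2\cosh s$ for $s\ge0$.

Next we check that
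\begin{equation}\label{eq:ball}
\E_0\exp\big(\theta\,\ell(\B)^{1/p}\big)<\infty .
\end{equation}
Let $p=1$ and $Tf=\int_\B G(\cdot,y)f(y)\,dy$. By \eqref{eq:EL} we have $T\psi=\psi/\Theta$, and $1\le C\psi$ on $\B$. Hence $\E_0\ell(\B)^k=k!\,(T^k1)(0)\le C\psi(0)\,k!\,\Theta^{-k}$, which gives \eqref{eq:ball}. If $p=2$, we choose $R$ with $\theta<\gamma_R\Theta$. By \eqref{eq:moments} and \eqref{eq:GR}, the moments of $\ell(\B)$ are bounded by those of $\gamma_R^{-2}\ell_R(\B)$. Then \eqref{eq:ball} follows from \eqref{eq:compare} and Theorem~\ref{the:KM}.

The inequality of \cite{BLL74} states that
\[
\int_{(\R^d)^k}\prod_nf_n\Big(\sum_ja_{nj}y_j\Big)\,dy\le\int_{(\R^d)^k}\prod_nf_n^*\Big(\sum_ja_{nj}y_j\Big)\,dy .
\]
Here the $a_{nj}$ are real, the $f_n\ge0$ are finitely many measurable functions vanishing at infinity, and $f_n^*$ is the symmetric decreasing rearrangement of $f_n$. We apply it to each term obtained by expanding \eqref{eq:moments} with $A=U$ and $R=\infty$. The factors $G(y_j,y_{j'})$ are symmetric decreasing functions of $y_j-y_{j'}$, so they do not change. The rearrangement of $G(x_i,\cdot)$ is $G(0,\cdot)$. The isodiametric inequality gives $|U|\le|B(0,\rho)|$, so the rearrangement of ${\bf 1}_U$ is at most ${\bf 1}_{B(0,\rho)}$. It follows that
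\[
\E_x\ell(U)^k\le\E_0\ell\big(B(0,\rho)\big)^k=\rho^{\alpha k}\,\E_0\ell(\B)^k .
\]
We conclude by \eqref{eq:compare} and \eqref{eq:ball}.
\end{proof}

For $p=1$, the second lemma is one half of the law of the iterated logarithm of \cite{CT62}. The lower bound for the moments by H\"older's inequality is a standard device, see \cite{Chen10}.

\begin{Lem}\label{lem:LIL}
$\P_0$-almost surely, $\displaystyle\limsup_{r\to0^+}\frac{\ell(B(0,r))}{\phi(r)}\ge\Theta^{-p}$.
\end{Lem}

\begin{proof}
Fix $\theta>\Theta$ and choose $R\ge3$ with $\gamma_R\theta\ge\Theta$. Fix also $z=(z_1,\ldots,z_p)$ with $|z_i|=2$. We claim that $X=\ell_R(\B)^{1/p}$ satisfies
\begin{equation}\label{eq:infinite}
\E_z\,e^{\theta X}=+\infty .
\end{equation}
Below, $c$ denotes positive constants that do not depend on $k$ or $n$. The functions $G_R(z_i,\cdot)$ are bounded away from zero on $\B$. By \eqref{eq:moments} and \eqref{eq:GR},
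\[
\E_zX^{pk}\ge c\,\gamma_R^{pk}\,\|\Phi_k\|_{L^p(\B^k)}^p,\qquad\text{where}\quad
\Phi_k(y)=\sum_\sigma\prod_{j=2}^kG(y_{\sigma(j-1)},y_{\sigma(j)}).
\]
The function $f=\psi^{2p-2}$ has norm one in the dual of $L^p(\B)$. We test $\Phi_k$ against $f(y_1)\cdots f(y_k)$, insert the factor $\psi(y_k)/\psi(0)\le1$ and apply \eqref{eq:EL} to $y_k,\ldots,y_2$ in turn. This gives
\[
\|\Phi_k\|_{L^p(\B^k)}\ge k!\int_{\B^k}f(y_1)\prod_{j=2}^kG(y_{j-1},y_j)f(y_j)\,dy\ge c\,k!\,\Big(\frac p\Theta\Big)^{k}.
\]
Since $(pk)!\le p^{pk}(k!)^p$, we get $\theta^{pk}\,\E_zX^{pk}/(pk)!\ge c$ for all $k$. This proves \eqref{eq:infinite}.

Let $q_n(x)=\P_x(e^{\theta X}>n)$, so that $\sum_nq_n(z)=+\infty$. A path does not contribute to $\ell_R(\B)$ before it hits $\B$. By the strong Markov property, $q_n$ is therefore harmonic in each variable $x_i$ on the annulus $1<|x_i|<3$. Harnack's inequality, applied to one variable at a time, yields
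\begin{equation}\label{eq:harnack}
q_n(x)\ge c\,q_n(z)\qquad\text{whenever }|x_1|=\cdots=|x_p|=2 .
\end{equation}

Now we start the motions at the origin and set $r_n=R^{-n}$. Let $\sigma^i_n$ and $\tau^i_n$ be the first times at which $|W^i|$ equals $2r_n$ and $Rr_n$, respectively. Let $A_n$ be the event that the intersection measure of the pieces $W^i|_{[\sigma_n^i,\tau_n^i]}$ gives $B(0,r_n)$ a mass greater than $r_n^\alpha(\theta^{-1}\log n)^p$.

If $n'>n$, then $\tau^i_{n'}\le\sigma_n^i$. So $A_{n'}$ is determined by the paths stopped at the times $\sigma^i_n$. Conditionally on these stopped paths, $A_n$ has probability at least $c\,q_n(z)$, by the strong Markov property, scaling and \eqref{eq:harnack}. It follows that
\[
\P_0\Big(\bigcap_{n=M}^NA_n^c\Big)\le\prod_{n=M}^N\big(1-c\,q_n(z)\big)\longrightarrow0\qquad\text{as }N\to\infty
\]
for every $M$. Hence infinitely many $A_n$ occur almost surely. Since $\log\log(1/r_n)\sim\log n$, the upper limit in the statement is at least $\theta^{-p}$. We conclude by letting $\theta\downarrow\Theta$.
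\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
We always have $D^\phi\le F^\phi$, so two inequalities have to be proved.

We begin with the upper bound for $F^\phi$. Fix $\ep>0$ and a compact set $Z\subset\R^d\setminus\{0\}$. Set $\rho=(1+\ep)/2$ and let $t>\rho^\alpha\Theta^{-p}$. We can choose $\theta<\Theta$ such that
\[
\kappa=\theta\,(\rho^{-\alpha}t)^{1/p}>1 .
\]
Consider a grid of closed cubes of diameter $\ep/2$. Let $\cU$ be the family of those nonempty unions of grid cubes that have diameter at most $1+\ep$. Every set of diameter at most $r$ is contained in $rU$ for some $U\in\cU$. Each cube belongs to a bounded number of elements of $\cU$, so at most $Cr^{-d}$ of the sets $rU$ meet $Z$. Here and below, $r$ is small and $C$ does not depend on $r$ or $U$.

Lemma~\ref{lem:exp}, used with an exponent between $\theta$ and $\Theta$, gives
\[
\sup_x\E_x\big[\ell(U);\ \ell(U)>b\big]\le C\exp\big(-\theta(\rho^{-\alpha}b)^{1/p}\big)\qquad\text{for }U\in\cU,\ b>0 .
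\]
Suppose that $rU$ meets $Z$. Each motion hits $rU$ with probability at most $Cr^{d-2}$, and $\ell(rU)=0$ unless all of them do. We apply the strong Markov property at the hitting times, rescale and take $b=t(\log\log(1/r))^p$. Since $p(d-2)+\alpha=d$, we obtain
\[
\E_0\big[\ell(rU);\ \ell(rU)>t\phi(r)\big]\le C\,r^{d}\,\big(\log(1/r)\big)^{-\kappa}.
\]
Let $H_r$ be the union of the sets $rU$ that meet $Z$ and satisfy $\ell(rU)>t\phi(r)$. Summing over $U$, we get
\[
\E_0\,\ell(H_r)\le C\big(\log(1/r)\big)^{-\kappa}.
\]
This is summable along $r_n=(1+\ep)^{-n}$. Hence almost surely $\ell$-a.e.\ $x\in Z$ belongs to only finitely many of the sets $H_{r_n}$.

Take such a point $x$ and a closed set $S\ni x$ with $r_{n+1}<\diam S\le r_n$, where $n$ is large. Then $S\subset r_nU$ for some $U\in\cU$, and $\ell(r_nU)\le t\phi(r_n)$ because $x\notin H_{r_n}$. Therefore
\[
F^\phi(\ell,x)\le t\lim_{n\to\infty}\frac{\phi(r_n)}{\phi(r_{n+1})}=t\,(1+\ep)^\alpha .
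\]
We now let $t\downarrow\rho^\alpha\Theta^{-p}$, $\ep\downarrow0$ and $Z\uparrow\R^d\setminus\{0\}$ along sequences. This shows that $F^\phi(\ell,x)\le2^{-\alpha}\Theta^{-p}$ for $\ell$-a.e.\ $x$.

For the lower bound for $D^\phi$, we transfer Lemma~\ref{lem:LIL} to typical points by a Palm formula of the kind used by Le Gall \cite{LG87}. Write ${\bf W}=(W^1,\ldots,W^p)$, and for $s\in[0,+\infty)^p$ set
\[
\Delta_s{\bf W}=\big(W^i_{s_i+\,\cdot}-W^i_{s_i}\big)_{i=1,\ldots,p}.
\]
Let $Q=[0,T]^p$. For every bounded continuous function $h$ on the space of $p$-tuples of paths, we have
\begin{equation}\label{eq:palm}
\E_0\int_Qh(\Delta_s{\bf W})\,d\nu(s)=\E_0\nu(Q)\cdot\E_0h({\bf W}).
\end{equation}
Indeed, let us divide $Q$ into small cubes and replace $s$ by the upper corner of its cube. The mass of a cube is independent of the increments after this corner, so the identity holds for the modified integrand. Dominated convergence then gives \eqref{eq:palm}.

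Both sides of \eqref{eq:palm} define finite measures, so the formula extends to bounded Borel functions $h$. It follows that almost surely, for $\nu$-a.e.\ $s$, the paths $\Delta_s{\bf W}$ have an intersection measure $\ell^s$ that satisfies the conclusion of Lemma~\ref{lem:LIL}. For $\nu$-a.e.\ $s$, all the points $W^i_{s_i}$ equal the same point $x$. Then Definition~\ref{def:ell} gives $\ell^s(B(0,r))\le\ell(B(x,r))$ for all $r$. Since $\phi(2r)\sim2^\alpha\phi(r)$, we get $D^\phi(\ell,x)\ge2^{-\alpha}\Theta^{-p}$ for $\ell$-a.e.\ $x$.
\end{proof}

\section{Formulae for paths and double points}\label{sect:formulae}

We now pass from densities to measures, and then we compute $\Theta$.

\begin{The}[Variational formula]\label{the:variational}
Almost surely,
\[
\cH^\phi\res\Sigma=\cS^\phi\res\Sigma=2^\alpha\,\Theta^p\,\ell .
\]
\end{The}

\begin{proof}
By Theorems~\ref{the:density} and \ref{the:main}, we only need $\cH^\phi\res\Sigma\ll\ell$. For $p=2$, this is contained in Le Gall's theorem that the two measures are proportional, \cite{LG87}, \cite{LG89}, see also \cite[Section~2.1]{KM02}.

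For $p=1$, formula \eqref{eq:CT} shows that almost surely $\cH^\phi(W(I))\le c_d|I|$ for all intervals $I$ with rational endpoints. By covering, $\cH^\phi(W(N))=0$ whenever $|N|=0$. If $\ell(A)=0$, we apply this to $N=W^{-1}(A)$, whose image is $A\cap\Sigma$.
\end{proof}

Let us regard the minimizer $\psi$ as a function of $s=|x|$. It is of class $C^1$, and $s^{d-2}\psi(s)$ is constant for $s\ge1$. Hence
\begin{equation}\label{eq:radial}
\psi''+\frac{d-1}s\,\psi'+\frac{2\Theta}p\,\psi^{2p-1}=0\ \text{ on }(0,1),\qquad\big(s^{d-2}\psi\big)'(1)=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{the:path}]
Let $p=1$, $a=d/2-1$ and $k=\sqrt{2\Theta}$. The bounded solutions of the equation in \eqref{eq:radial} are the multiples of $s^{-a}J_a(ks)$. Since $(s^aJ_a(s))'=s^aJ_{a-1}(s)$, the boundary condition means that $J_{a-1}(k)=0$. As $\psi$ is positive, $k$ is smaller than the first positive zero of $J_a$. The positive zeros of $J_{a-1}$ and $J_a$ interlace, so $k=j_{a-1}=j_{d/2-2}$. The constant in Theorem~\ref{the:variational} is therefore $4\Theta=2j_{d/2-2}^2$.

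It remains to check that $\ell(W[0,t])=t$. The set $W[0,t]$ is Lebesgue negligible, so the Markov property gives $\P_0(W_s\in W[0,t])=0$ for every $s>t$. By Fubini's theorem, the equality holds almost surely for all rational $t$. It extends to all $t$ by monotonicity.

Finally, $J_{-1/2}$ and $J_{1/2}$ are multiples of $s^{-1/2}\cos s$ and $s^{-1/2}\sin s$. Thus $j_{-1/2}=\pi/2$ and $j_{1/2}=\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:double}]
Let $p=2$, $d=3$ and $\xi=\psi(0)\sqrt\Theta$. By \eqref{eq:radial}, we have $\psi(s)=\psi(0)\,u(\xi s)$ on $[0,1]$, where $u$ solves \eqref{eq:LE}. Moreover $(su)'(\xi)=0$. On $(0,\xi]$ we have $(su)''=-su^3<0$. So $\xi$ is the first positive critical point of $su(s)$, and $m=\xi u(\xi)$.

Equation \eqref{eq:LE} gives the Pohozaev identity
\[
\frac d{ds}\Big(2s^3(u')^2+s^3u^4+2s^2uu'\Big)=s^2u^4 .
\]
Since $u'(\xi)=-u(\xi)/\xi$, it follows that $\int_0^\xi s^2u^4\,ds=\xi^3u(\xi)^4$. The normalization of $\psi$ becomes
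\[
1=4\pi\,\psi(0)^4\,\xi^{-3}\int_0^\xi s^2u^4\,ds=4\pi\,\psi(0)^4\,u(\xi)^4=\frac{4\pi m^4}{\Theta^2}.
\]
The constant in Theorem~\ref{the:variational} is therefore $2\Theta^2=8\pi m^4$.
\end{proof}

\section{Vertical sections and Brownian graphs}\label{sect:graph}

In this section, $\mu$ is the image of the Lebesgue measure on $[0,+\infty)$ under $t\mapsto(t,W_t)$, and $\phi$ is the gauge of Theorem~\ref{the:graph}. By \cite{JP68}, \cite{PT69} and \cite{Xiao97}, the process $t\mapsto\cH^\phi(\Gr[0,t])$ is almost surely finite. It is continuous and nondecreasing, with stationary independent increments. Hence it is a deterministic linear function, and
\begin{equation}\label{eq:acgraph}
\cH^\phi\res\Gr[0,+\infty)\ll\mu .
\end{equation}

We first consider $d=1$, with a fixed norm on $\R^2$. For a compact set $K\subset\R^2$, we define
\[
w_K(s)=\big|\{y\in\R:(s,y)\in K\}\big| ,
\]
so that $w=w_{B(0,1/2)}$. The next lemma takes the place of the isodiametric inequality.

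\begin{Lem}\label{lem:sections}
If $K$ is compact and $\diam K\le\lambda$, then $\int w_K^2\le\lambda^3\int w^2$.
\end{Lem}

\begin{proof}
By scaling we may assume that $\lambda=1$. Let $h>0$ and suppose that $w_K(s)>h$ and $w_K(s')>h$. Let $[a,b]$ and $[a',b']$ be the convex hulls of the sections of $K$ at $s$ and $s'$. The points $(s-s',b-a')$ and $(s-s',a-b')$ belong to $K-K\subset B(0,1)$, and their heights differ by more than $2h$. By convexity of the ball, $w((s-s')/2)>h$.

The function $w$ is even, and concave on its support. So $\{w>h\}$ is an interval symmetric about zero, and its length is at least $|s-s'|$. This proves that $|\{w_K>h\}|\le|\{w>h\}|$. We multiply by $2h$ and integrate.
\end{proof}

The blow-up of $\mu$ is governed by the functional law of the iterated logarithm for local time. We derive the form that we need from Strassen's theorem and L\'evy's identity, as in \cite{CR83}.

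\begin{Lem}\label{lem:blowup}
Let $d=1$, let $t>0$ and let $K$ be a finite union of compact rectangles with sides parallel to the axes. Then almost surely
\[
\limsup_{r\to0^+}\frac{\mu\big((t,W_t)+rK\big)}{\phi(r)}=\sqrt2\,\|w_K\|_{L^2}.
\]
\end{Lem}

\begin{proof}
Let $L(s,y)$ be the jointly continuous local time of a linear Brownian motion started at zero. We first show that almost surely
\begin{equation}\label{eq:osc}
\omega(r):=\sup\big\{|L(s,y)-L(s,0)|:\ s\le r,\ |y|\le r\big\}=o(\sqrt r)\qquad\text{as }r\to0^+ .
\end{equation}
For every $q\ge2$ we have $\E\sup_{s\le1}|L(s,y)-L(s,y')|^q\le C_q|y-y'|^{q/2}$ on $[-1,1]$, see \cite[Chapter~VI, \S1]{RY99}. By Kolmogorov's criterion, the supremum of $|y|^{-1/4}|L(s,y)-L(s,0)|$ over $s\le1$ and $0<|y|\le1$ is integrable. Scaling gives $\E\,\omega(r)\le Cr^{1/2+1/8}$. Hence $\sum_n2^{n/2}\omega(2^{-n})$ is almost surely finite, and \eqref{eq:osc} follows because $\omega$ is monotone.

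The processes $s\mapsto W_{t\pm s}-W_t$, for $0\le s\le t$, are independent Brownian motions. Let $L^\pm$ be their local times, and fix $T$ with $K\subset[-T,T]^2$. We split $K$ into rectangles with disjoint interiors, each lying on one side of the vertical axis. Applying the occupation formula and \eqref{eq:osc} to each rectangle, we obtain
\begin{equation}\label{eq:reduce}
\mu\big((t,W_t)+rK\big)=r\sum_\pm\int_0^Tw_K(\pm s)\,d_sL^\pm(rs,0)+o(r^{3/2}).
\end{equation}

For a continuous function $f$, let $\bar f(s)=\max_{[0,s]}f$. For $f=(f^+,f^-)\in C([0,T],\R^2)$, we define
\[
\Lambda(f)=\sum_\pm\int_0^Tw_K(\pm s)\,d\overline{f^\pm}(s).
\]
Since $w_K$ is a step function, $\Lambda$ is continuous for the uniform norm. By L\'evy's identity, $L^+(\cdot,0)$ and $L^-(\cdot,0)$ have the joint law of the running maxima of the two coordinates of a planar Brownian motion $V$. In view of \eqref{eq:reduce}, the upper limit in the statement has the law of
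\[
\sqrt2\,\limsup_{r\to0^+}\Lambda(V_r),\qquad\text{where}\quad V_r(s)=\frac{V(rs)}{\sqrt{2r\log\log(1/r)}} .
\]
We use Strassen's theorem for small times, \cite{Str64}, \cite{Gan93}. Almost surely, $V_r$ is relatively compact as $r\to0^+$, and its limit points are exactly the absolutely continuous $f$ with $f(0)=0$ and $\int_0^T|f'|^2\le1$. So the last upper limit is the maximum of $\Lambda$ over these functions.

The derivative of $\overline{f^\pm}$ is almost everywhere at most $|(f^\pm)'|$. Hence $\Lambda(f)\le\|w_K\|_{L^2}$ by the Cauchy--Schwarz inequality. If $\|w_K\|_{L^2}>0$, equality holds for $(f^\pm)'(s)=w_K(\pm s)/\|w_K\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:graph}]
Let $d=1$. By Fubini's theorem, almost surely the conclusion of Lemma~\ref{lem:blowup} holds for a.e.\ $t$, simultaneously for all finite unions $K$ of rectangles with rational vertices. Fix such a $t$ and set $z=(t,W_t)$.

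Given $\ep>0$, take a grid of squares with rational vertices and diameter at most $\ep/2$. Only finitely many unions $K$ of grid squares contain the origin and have diameter at most $1+\ep$. Every set $S\ni z$ of diameter $r$ is contained in $z+rK$ for one of them. Lemmas~\ref{lem:sections} and \ref{lem:blowup} give
\[
F^\phi(\mu,z)\le\sqrt2\,(1+\ep)^{3/2}\,\|w\|_{L^2}.
\]
On the other hand, $D^\phi(\mu,z)\ge\sqrt2\,\|w_K\|_{L^2}$ for every finite union $K\subset B(0,1/2)$ of rational rectangles. We let $\ep\to0^+$ and let $K$ exhaust the interior of the ball. This shows that both densities equal $\sqrt2\,\|w\|_{L^2}$. The formula in (1) now follows from \eqref{eq:acgraph} and Theorem~\ref{the:density}, since $\mu(\Gr[0,t])=t$. For the Euclidean norm, $w(s)^2=1-4s^2$ on $[-1/2,1/2]$, so $\int w^2=2/3$ and the constant is $\sqrt3/2$.

Let $d\ge3$, and let $\pi:\R^{1+d}\to\R^d$ be the projection onto the space variable. We have $\mu(S)\le\ell(\pi S)$ and $\diam\pi S\le\diam S$. Theorem~\ref{the:main} with $p=1$ then gives $F^\phi(\mu,(t,W_t))\le1/(4\Theta)$ for a.e.\ $t$.

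For the opposite bound, fix $t$ and apply the proof of Lemma~\ref{lem:LIL} to $W_{t+\,\cdot}-W_t$. The sojourn time counted by the event $A_n$ is spent before the time $\tau^1_n$. Since $\E\,\tau^1_n\le(Rr_n)^2$, almost surely $\tau^1_n/r_n\to0$. The corresponding part of the graph therefore lies in a ball of centre $(t,W_t)$ and radius $(1+o(1))r_n$. Hence $D^\phi(\mu,(t,W_t))\ge1/(4\Theta)$ almost surely. By Fubini's theorem, \eqref{eq:acgraph} and Theorem~\ref{the:density}, the formula in (2) holds with the constant $4\Theta=2j_{d/2-2}^2$.
\end{proof}

\begin{Exa}
Let $d=1$. For the norm $\max\{|s|,|y|\}$ we have $\int w^2=1$, so the graph over $[0,t]$ has measure $t/\sqrt2$. For the norm $|s|+|y|$ we have $\int w^2=1/3$, and the measure is $\sqrt{3/2}\;t$.
\end{Exa}

\end{document}
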